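\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Buf}{\mathrm{Buf}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}

\title{Beating Factor Two for $k$-Edge-Connectivity for Every Fixed $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is an absolute constant $\epsilon>0$ such that, for every fixed $k$, the $k$-edge-connected spanning subgraph ($k$-ECSS) problem with arbitrary nonnegative costs has a randomized polynomial-time $(2-\epsilon)$-approximation. The output is fully $k$-edge-connected and uses each edge at most once. This improves on the factor $2$ obtained by Khuller and Vishkin in 1992.

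The algorithm buys a random set of edges and completes it optimally in the directed relaxation. To analyze it, we overwrite a fractional solution with independently sampled local solutions, which we call patches. Each patch fades out at a rate set by the slack of the nearby cuts, so that connectivity survives even though the patches disagree.
\end{abstract}

\section{Introduction}

The $k$-edge-connected spanning subgraph ($k$-ECSS) problem asks for the cheapest network that survives any $k-1$ edge failures. Its input is a multigraph $G=(V,E)$ with costs $c\in\mathbb{Q}_{\ge0}^E$. A \emph{solution} is a set $X\subseteq E$ for which $(V,X)$ is $k$-edge-connected, and $\OPT$ is the least cost $c(X)$ of a solution. The case $k=1$ is the minimum spanning tree problem, and every case $k\ge2$ is APX-hard~\cite{Pri11}.

Khuller and Vishkin~\cite{KV94} gave a $2$-approximation for all $k$, and Jain's iterative rounding~\cite{Jai01} achieves the same factor. Hershkowitz, Klein, and Zenklusen~\cite{HKZ24} single out an improvement, for even one value of $k\geq 2$, as a major open problem. So do Fu, Klein, and Koh~\cite{FKK26}.

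Progress has come in three forms. The first restricts the costs. Unit costs admit a factor $1+2/k$~\cite{GGTW09}. For $k=2$, factors below $2$ are known for costs in $\{0,1\}$~\cite{GJT22} and, by recent work of Hommelsheim and Kollenberg~\cite{HK26}, for positive costs of bounded ratio. The second assumes that a $(k-1)$-edge-connected spanning subgraph is free. Here Traub and Zenklusen~\cite{TZ21,TZ23} broke the barrier and came arbitrarily close to $1.5$, and Cohen-Addad, Drygala, Klein, and Svensson~\cite{CDKS26} reached $1.49$ for $k=2$. The third gives up some connectivity. The ghost value algorithm of~\cite{HKZ24} finds a $(k-10)$-edge-connected subgraph of cost at most $\OPT$. The loss has since been lowered to $2$ for even $k$ and $3$ for odd $k$~\cite{NC25,KS25,Nut25}, and to $1$ for $k=3$~\cite{FKK26}. These guarantees do not settle the question, because the last unit of connectivity can account for the entire cost.

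In this work we beat the factor $2$ with arbitrary costs, with no free subgraph, and with no loss in connectivity.

\begin{theorem}\label{thm:main}
There is an absolute constant $\epsilon>0$ such that, for every fixed $k\ge2$, a randomized polynomial-time algorithm returns, on every feasible $k$-ECSS instance, a solution of expected cost at most $(2-\epsilon)\cdot\OPT$.
\end{theorem}

\noindent Since costs may be zero, Theorem~\ref{thm:main} also covers the weighted augmentation of an arbitrary graph to edge-connectivity $k$, however many units are missing.

The result has three limitations. The constant $\epsilon$ is extremely small. It does not depend on $k$, but the exponent of the running time does, so the case where $k$ is part of the input stays open. Finally, the guarantee is relative to $\OPT$, and we do not bound the integrality gap of the cut LP.

Section~\ref{sec:sketch} sketches the proof. Section~\ref{sec:rounding} reduces Theorem~\ref{thm:main} to a rounding theorem. Section~\ref{sec:alg} describes the rounding algorithm, and Section~\ref{sec:analysis} analyzes it.

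\subsection{Barriers to Directed Rounding and Patches to Overcome Them}\label{sec:sketch}

\paragraph{The Directed Approach.}
Fix a root and replace each edge by two opposite arcs. A fractional solution $x$, copied onto both arcs, sends $k$ units into every set that avoids the root. The polytope of such arc vectors is integral, which gives a solution of cost at most $2c^\top x$. This bound is wasteful whenever both arcs of an edge are used. For instance, if both have value $3/5$, then buying the edge outright saves $c_e/5$. So we would like a random feasible arc vector, with mean about $x$, in which the two arcs of an edge are often large together.

\paragraph{Barriers to Correlating the Two Arcs.}
Suppose that $x$ is an average of solutions and that we can sample such a solution locally, near any chosen place. To gain a constant fraction of the cost we must sample at many places at once, and the samples will disagree. If $u$ and $v$ take their entering arcs from different samples, each may rely on the other, and nothing enters $\{u,v\}$. In tree augmentation the relevant cuts are laminar and this does not matter. For $k$-ECSS, all cuts whose value is within a constant factor of $k$ are at risk, and these cuts cross freely. They can also be nested to unbounded depth, so a small loss per level is not affordable.

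\paragraph{Overcoming the Barriers with Patches.}
We use four steps.
\begin{enumerate}[(i)]
\item \textbf{Phases.} We group the edges into phases so that each relevant cut has nearly all its mass in one phase or in a cheap buffer. Within a phase, disjoint \emph{clusters} cover the relevant cuts, and each such cut meets $O(1)$ clusters.
\item \textbf{Patches.} Around a sparse random set of clusters we replace $x$ by $(1-\varphi)x+\varphi w$, where $w$ is a local solution. The weight $\varphi$ equals $3/5$ at the center, and inside a relevant cut it varies no more than the slack of that cut permits. By submodularity, such a $\varphi$ can vanish outside $O(1)$ clusters.
\item \textbf{Near edges.} A dynamic program finds local solutions that are integral on the important edges of a cluster. This gives a saving on edges within a cluster or between nearby clusters.
\item \textbf{Far edges.} Edges between distant clusters are sampled independently. A supermodularity argument shows that the two patches at the ends of a sampled edge can usually both use it. This keeps $\epsilon$ independent of $k$.
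\end{enumerate}

Several ingredients have precedents. The near/far distinction parallels in-links and cross-links in tree augmentation~\cite{Adj19,FGKS18}. The closest relative is~\cite{CDKS26}, which samples consistent local solutions along a given tree and treats correlated and uncorrelated links separately. The buffers are a form of Baker's shifting~\cite{Bak94}. Clusters are built by posimodular uncrossing, as in~\cite{LM13}, and by splitting along weak internal cuts, as in~\cite{HLRW24}. Lemma~\ref{lem:reveal} is in the spirit of treewidth reduction~\cite{MOR13}. Belgi and Nutov~\cite{BN26} also use a metric to localize a rounding, for node-connectivity. The outer loop is the round-or-cut method~\cite{CFLP00}.

\section{Main Rounding Theorem}\label{sec:rounding}

Throughout, $k\ge2$ is fixed, $G$ has no loops, and $r\in V$ is an arbitrary root. A \emph{cut} is a nonempty set $U\subseteq V\setminus\{r\}$. We write $\delta(U)$ for the edges with exactly one endpoint in $U$, $E[U]$ for those with both, and $E(S,T)$ for the edges between disjoint sets $S$ and $T$. The feasible region of the cut LP is
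\[
P=\{x\in[0,1]^E : x(\delta(U))\ge k\text{ for every cut }U\}.
\]

\begin{theorem}[Main Rounding Theorem]\label{thm:round}
There is an absolute constant $\epsilon>0$ and, for each fixed $k\geq 2$, a polynomial-time algorithm that, given a rational $x\in P$, does one of the following.
\begin{enumerate}[nosep]
\item \textbf{Cut:} it returns a linear inequality that $x$ violates and that the incidence vector $\chi^X$ of every solution $X$ satisfies.
\item \textbf{Round:} it returns a random solution of expected cost at most $(2-\epsilon)c^\top x$.
\end{enumerate}
Randomness is used only after the algorithm has decided to round.\footnote{We assume exact sampling from explicit rational distributions. The output never costs more than $2c^\top x$, so sampling approximately with fair coins affects only the value of $\epsilon$.}
\end{theorem}

We rely on the following standard facts. Let $A$ contain the two orientations of every edge, and let $\delta^-(U)$ be the set of arcs entering $U$. An arc inherits the cost of its edge. A vector on edges is also read as a vector on arcs, with the same value in both directions.
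\begin{enumerate}[(F1)]
\item The polytope $\vec P=\{y\in[0,1]^A: y(\delta^-(U))\ge k\text{ for every cut }U\}$ is integral, and a cheapest vertex can be found in polynomial time~\cite[Chapter~53]{Sch03}.
\item For any multigraph $(W,H)$, the vectors $w\in[0,1]^H$ with $w(H[U])\le k(|U|-1)$ for all nonempty $U\subseteq W$ form the independence polytope of a matroid~\cite[Chapter~51]{Sch03}.
\item For $x\in P$ and constant $\alpha$, the cuts with $x(\delta(U))\le\alpha k$ are polynomially many and can be listed in polynomial time~\cite{KS96,NNI97}.
\item For rational polytopes whose vertices have polynomial encoding length, optimization and separation are polynomial-time equivalent. Either one allows us to write a given point of the polytope as a convex combination of vertices in polynomial time~\cite[Chapter~6]{GLS88}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:round}]
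Scale the costs to integers. For an integer $\gamma$, run the ellipsoid method to find a point in the convex hull of the solutions of cost at most $\gamma$. If a queried point $x$ lies outside $P$ or has $c^\top x>\gamma$, answer with the violated constraint. Otherwise apply Theorem~\ref{thm:round}, and stop if it rounds. For $\gamma\ge\OPT$ the hull is nonempty, and the algorithm must round at any of its points, so the run stops in this way. Binary search therefore yields some $\gamma\le\OPT$ whose run rounds a point $x$ with $c^\top x\le\gamma$.
\end{proof}

The rounding algorithm only has to decide which edges to buy outright. For $F\subseteq E$ and $y\in\mathbb{R}^A$, let $\vec F$ be the set of arcs of edges in $F$, and put
\[
\cost(F,y)=c(F)+\sum_{a\in A\setminus\vec F}c_ay_a,\qquad \Psi(F)=\min_{y\in\vec P}\cost(F,y).
\]
By (F1), we can compute a solution of cost at most $\Psi(F)$: add to $F$ the edges underlying an integral minimizer. This is feasible because arcs entering the same cut come from distinct edges. We call this solution the \emph{completion} of $F$. Small additive errors are harmless when bounding $\Psi$.

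\begin{observation}\label{obs:scale}
Let $0\le\eta<1$. If $y\in[0,1]^A$ has $y(\delta^-(U))\ge k-\eta$ for every cut $U$, then $\Psi(F)\le\cost(F,y)/(1-\eta)$.
\end{observation}
\begin{proof}
Let $y'_a=\min\{1,y_a/(1-\eta)\}$. If exactly $j<k$ arcs entering $U$ have $y'_a=1$, then the other entering arcs have $y$-mass at least $k-j-\eta\ge(k-j)(1-\eta)$. Hence $y'\in\vec P$.
\end{proof}

\section{Algorithm for the Rounding Theorem}\label{sec:alg}

Fix $x\in P$. We use the following absolute constants. Their order matters much more than their values.
\begin{gather*}
\ell=21,\qquad D=(61\ell^2)^\ell,\qquad p_2=\frac1{500D^4},\qquad q=\frac{p_2^2}{80},\qquad \theta=\frac{q^2}8,\qquad M=D^6\Bigl(1+\frac3\theta\Bigr),\\
p_1=\frac1{1280M^3},\qquad \epsilon=\frac{p_1}{160},\qquad \xi=\frac{\epsilon}{100M},\qquad L=\lceil1/\xi\rceil.
\end{gather*}
We also use the threshold $\tau=\xi^3/k$.

\paragraph{Solid Cuts and Clusters.}
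A set $U$ \emph{splits} $S$ if $S\cap U$ and $S\setminus U$ are both nonempty. For edge weights $h$, a vertex set $S$ is \emph{$\gamma$-connected} if $h(E(S\cap U,S\setminus U))\ge\gamma$ whenever $U$ splits $S$. The weights are $x$ unless stated otherwise. A cut $U$ is \emph{small} if $x(\delta(U))<5k/2$. It is \emph{solid} if it is small and both $U$ and $V\setminus U$ are $(k/20)$-connected. Our basic structural tool, proved in Section~\ref{sec:structure}, is the following.

\begin{lemma}\label{lem:cover}
Let $h\in\mathbb{Q}^E_{\ge0}$ give every cut value at least $k$, let $m\in\mathbb{Q}_{\ge0}^V$, and put $d(U)=h(\delta(U))+m(U)$. Let $\Lambda\ge1$, let $\mathcal D$ be a family of cuts closed under taking nonempty subsets, and let $\cU=\{U\in\mathcal D:d(U)\le\Lambda k\}$. Then there is a family $\cC\subseteq\cU$ of disjoint sets, each $(k/5)$-connected for $h$, such that every $U\in\cU$ is contained in the union of at most $7\Lambda$ of them. Given $\cU$, it can be computed in time polynomial in $\Lambda$ and the input size.
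\end{lemma}

\paragraph{Phases.}
For $Y\subseteq E$ let $m_Y(U)=\sum_{v\in U}x(\delta(v)\cap Y)$. We say that $Y$ \emph{touches} $U$ if $m_Y(U)\ge\tau$. Define the monotone operator
\[
\cl(Y)=Y\cup\bigcup\{\delta(U): U\text{ is solid and $Y$ touches }U\}.
\]
Phase $i$ starts with a set $O_i$ of \emph{old} edges, where $O_1=\emptyset$. A cut is \emph{open} in phase $i$ if
\[
d_i(U):=x(\delta(U))+\frac{k}{\xi^2}\,m_{O_i}(U)\le3k.
\]
If no cut is open, the construction ends. Otherwise we apply Lemma~\ref{lem:cover} to the open cuts, with $d=d_i$ and $\Lambda=3$, and obtain the \emph{clusters} $\cC_i$. Each open cut lies in the union of at most $\ell$ clusters. A cluster is always considered together with its phase. Next, put
\[
Y_i^0=O_i\cup\bigcup_{C\in\cC_i}\delta(C),\qquad Y_i^{j+1}=\cl(Y_i^j).
\]
Choose $j_i\in\{L+1,\dots,2L\}$ so that the \emph{buffer} $\Buf_i=Y_i^{j_i+1}\setminus Y_i^{j_i-1}$ minimizes $\sum_{e\in\Buf_i}c_ex_e$. Set $O_{i+1}=Y_i^{j_i}$. The edges of phase $i$ are $E_i=O_{i+1}\setminus O_i$.

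A solid cut \emph{belongs to phase $i$} if $O_{i+1}$ touches it and $O_i$ does not. It is then \emph{interior} if $Y_i^{j_i-1}$ touches it, and a \emph{border} cut otherwise.

\paragraph{Near and Far Clusters.}
Let $\Gamma_i$ be the graph on $\cC_i$ in which two clusters are adjacent if some open $(k/20)$-connected cut meets both. The \emph{territory} $W(Z)$ of a set $Z\subseteq\cC_i$ is the union of the clusters within distance $2$ of $Z$ in $\Gamma_i$. We abbreviate $W(\{C\})$ to $W(C)$. Clusters $C,C'\in\cC_i$ are \emph{$\gamma$-separated} if
\[
W(C)\cap W(C')=\emptyset\quad\text{and}\quad x\bigl(E(W(C),W(C'))\bigr)\le\gamma k.
\]
They are \emph{far} if they are $\theta$-separated, and \emph{near} otherwise. Let $Z(C)$ be the set of clusters near $C$, which includes $C$ itself.

\paragraph{The Test.}
The next lemma decides whether we cut or round. We prove it in Sections~\ref{sec:test} and~\ref{sec:time}.

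\begin{lemma}\label{lem:test}
In deterministic polynomial time, we can find either an inequality as in the first outcome of Theorem~\ref{thm:round}, or an explicit distribution $\mu_C$ over pairs $(w,K)$ for every cluster $C$, with these properties.
\begin{enumerate}[(a),nosep]
\item Always $w\in P$ and $K\subseteq\{e\in E:w_e=1\}$. Moreover, $\Ex[w]=x$.
\item With $\kappa^C_e=\Pr_{\mu_C}[e\in K]$, every interior cut $U$ of every phase $i$ satisfies
\[
\sum_{C\in\cC_i}\kappa^C\bigl(E(U\cap C,V\setminus U)\bigr)\ge k-\xi.
\]
\end{enumerate}
\end{lemma}

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 1: Main Algorithm.} All random choices are independent.
\begin{enumerate}[itemsep=2pt]
\item Compute the phases and apply Lemma~\ref{lem:test}. If it gives an inequality, return it.
\item \textbf{Near edges.} Mark each cluster with probability $p_1$. A marked $C\in\cC_i$ is \emph{active} if $W(Z(C))\cap W(Z(C'))=\emptyset$ for every other marked $C'\in\cC_i$. For each active $C\in\cC_i$, draw $(w,K)$ from $\mu_C$ and select the edges of $K\cap E_i$ with one endpoint in $C$ and the other in a cluster of $Z(C)$. Let $F_1$ be the set of all selected edges.
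\item \textbf{Far edges.} Mark each cluster afresh with probability $p_2$. A marked $C\in\cC_i$ is now \emph{active} if it is $(1/40)$-separated from every other marked $C'\in\cC_i$. Let $H_i$ be the set of edges of $E_i$ that join two active far clusters of $\cC_i$. Put each $e\in H=\bigcup_iH_i$ into $F_2$ with probability $qx_e$.
\item Return the cheapest of the completions of $\emptyset$, $F_1$, and $F_2$.
\end{enumerate}
\end{minipage}}
\end{center}

\paragraph{Algorithm Intuition.}
Property (b) of the test says that the integral parts $K$ nearly suffice, on average, to cover the cuts. If they carry little of the cost of $x$, then the directed relaxation is cheap and the completion of $\emptyset$ wins. Otherwise they carry a constant fraction of the cost on near edges or on far edges. We then show that the edges of $F_1$, respectively $F_2$, lower the directed optimum by more than they cost. The patches that certify this occur only in the analysis.

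\section{Analysis of the Algorithm}\label{sec:analysis}

We first establish the structure of the phases and show that true solutions pass the test. We then prove that patches preserve connectivity, bound the cost, and finish with the running time.

\subsection{Structure of Clusters and Phases}\label{sec:structure}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Start with at most $|V|$ members of $\cU$ that cover $\bigcup\cU$. Use the potential $\sum_{C\in\cC}(d(C)-k/2)$, each term of which is at least $k/2$. Apply the following operations as long as possible. All of them preserve the union of $\cC$.
\begin{itemize}
\item Suppose that members $C$ and $C'$ intersect. If one contains the other, delete the smaller. Otherwise $d(C\setminus C')+d(C'\setminus C)\le d(C)+d(C')$, so we can replace one of them by its difference with the other without raising its $d$-value.
\item Suppose that a member $C$ has a partition into nonempty sets $C_1,C_2$ with $h(E(C_1,C_2))<k/5$. Then $d(C_1)+d(C_2)<d(C)+2k/5$. Both terms are at least $k$, so $C_1,C_2\in\cU$. Replace $C$ by them.
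\item Suppose that some $U\in\cU$ contains at least $2\Lambda$ members. Replace them by $U$.
\end{itemize}
The last two operations lower the potential by at least $k/10$, so they occur at most $10\Lambda|V|$ times. The first does not raise the potential and lowers $\sum_{C}|C|$. The process thus ends after polynomially many steps. At that point a set $U\in\cU$ contains fewer than $2\Lambda$ members. It splits at most $5\Lambda$ members, as each of these contributes $k/5$ to $h(\delta(U))$.
\end{proof}

Small cuts that are not solid are made of two solid ones.

\begin{lemma}\label{lem:two}
A cut that is not solid has value more than $1.9k$. If such a cut $U$ is small, then there are solid cuts $U_1,U_2$ with $x(\delta(U_1)\cap\delta(U_2))<k/20$ such that either $U$ is their disjoint union, or $U_2\subsetneq U_1$ and $U=U_1\setminus U_2$.
\end{lemma}
\begin{proof}
Let $U$ be small but not solid. Partition $U$ or $V\setminus U$ into two nonempty sets with mass less than $k/20$ between them. In the first case call them $U_1$ and $U_2$. In the second, let $U_2$ be the one avoiding $r$ and put $U_1=U\cup U_2$. In both cases $\delta(U)$ is the symmetric difference of $\delta(U_1)$ and $\delta(U_2)$, so
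\[
x(\delta(U))>x(\delta(U_1))+x(\delta(U_2))-k/10\ge1.9k.
\]
This proves the first statement. It also gives $x(\delta(U_j))<1.6k$, so each $U_j$ is solid.
\end{proof}

\begin{lemma}\label{lem:phases}
The phases have the following properties.
\begin{enumerate}[(a),nosep]
\item Every $C\in\cC_i$ has $x(\delta(C))\le3k$, $m_{O_i}(C)\le3\xi^2$, and $Y_i^0\cap E[C]=\emptyset$.
\item There are at most $|E|$ phases. Each solid cut belongs to exactly one phase and is open in it.
\item An interior cut $U$ of phase $i$ has $\delta(U)\subseteq O_{i+1}$. A border cut has $x(\delta(U)\setminus\Buf_i)<\tau$.
\item $\sum_i\sum_{e\in\Buf_i}c_ex_e\le2\xi\,c^\top x$.
\item Closed neighborhoods in $\Gamma_i$ contain at most $D$ clusters.
\item For $C\in\cC_i$ and $\gamma>0$, at most $D^4(1+3/\gamma)$ clusters of $\cC_i$ are not $\gamma$-separated from $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The two bounds hold because $C$ is open. The set $O_i$ is a union of sets of the form $\delta(S)$. If one of them had an edge inside $C$, then $S$ would split $C$, giving $m_{O_i}(C)\ge k/5$. The other edges of $Y_i^0$ are not inside $C$ because clusters are disjoint.

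(b) By (a), $\delta(C)\not\subseteq O_i$, so every phase adds an old edge. At the end no cut is open, so a solid cut $U$ has $m_O(U)>\xi^2/2\ge\tau$ for the final old set $O$. Hence $U$ belongs to a unique phase $i$, and $d_i(U)\le x(\delta(U))+\xi\le3k$.

(c) The first claim follows from the definition of $\cl$. A border cut has $\delta(U)\subseteq Y_i^{j_i+1}$ and is not touched by $Y_i^{j_i-1}$.

(d) The $L$ possible buffers of phase $i$ lie in $Y_i^{2L+1}\setminus Y_i^L$, and an edge is in at most two of them. Since $Y_{i+1}^0\supseteq Y_i^{L+1}$, monotonicity gives $Y_{i+1}^L\supseteq Y_i^{2L+1}$. So the sets $Y_i^{2L+1}\setminus Y_i^L$ are disjoint, and averaging gives the bound $(2/L)c^\top x$.

(e) Call a pair of clusters heavy if the mass between them is at least $k/(20\ell^2)$. A cluster is in at most $60\ell^2$ heavy pairs. The at most $\ell$ clusters that meet an open $(k/20)$-connected cut are connected through heavy pairs. So adjacent clusters are joined by a path of fewer than $\ell$ heavy pairs.

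(f) At most $D^4$ territories $W(C')$ meet $W(C)$. A vertex lies in at most $D^2$ such territories, and $x(\delta(W(C)))\le3kD^2$. So the masses between $W(C)$ and the territories $W(C')$ disjoint from it sum to at most $3kD^4$.
\end{proof}

\subsection{Validity of the Test}\label{sec:test}

This subsection uses three constants that depend on $k$. They affect only the running time:
\[
\Delta=\lceil11\ell k^24^L/\xi\rceil,\qquad \lambda=7\Delta,\qquad b=\lceil1+8\Delta\lambda/\tau\rceil^{2L\lambda}.
\]
A \emph{scaffold} is a laminar family $\cK$ of cuts such that $x(\delta(S))\le2\Delta$ for all $S\in\cK$ and every member of $\cK\cup\{V\}$ has at most $b$ children. Here the children of $S$ are the maximal members of $\cK$ properly contained in $S$. Write $\delta(\cK)=\bigcup_{S\in\cK}\delta(S)$. A solution $X$ \emph{fits} $\cK$ if $|X\cap\delta(S)|\le2\Delta$ for all $S\in\cK$. Dynamic programming over all scaffolds gives the following, as we show in Section~\ref{sec:time}.

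\begin{lemma}\label{lem:dp}
There is a polytope $\cQ\subseteq[0,1]^E\times[0,1]^E$, with vertices of polynomial encoding length, over which we can optimize in polynomial time and such that:
\begin{enumerate}[(a),nosep]
\item every vertex has the form $(w,\chi^K)$ with $w\in P$ and $K\subseteq\{e:w_e=1\}$;
\item if a solution $X$ fits a scaffold $\cK$, then $(\chi^X,\chi^{X\cap\delta(\cK)})\in\cQ$.
\end{enumerate}
\end{lemma}

We want each solution $X$ to have a scaffold that captures the interior cuts at a given cluster. This can fail where $X$ is much denser than $x$. We measure that danger by affine functions, so that it can enter a linear constraint.

Fix a phase $i$ and a cluster $C\in\cC_i$. The \emph{rank} of a solid cut is the least $j$ for which $Y_i^j$ touches it. Interior cuts of phase $i$ have rank less than $2L$. For a variable vector $\tilde x\in\mathbb{R}^E_{\ge0}$, put $h=x+\tilde x$ and $\alpha_C=h(\delta(C))/\Delta$. For each solid cut $U$ that meets $C$ and has rank $j<2L$, define $\beta_{C,U}$ by induction on $j$.
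\begin{itemize}
\item If $U\not\subseteq C$, let $\beta_{C,U}=h(\delta(U))/\Delta$.
\item If $U\subseteq C$, let $I_U$ be the set of edges of $Y_i^j$ with an endpoint in $U$. Then $x(I_U)\ge\tau/2$. An edge $e\in I_U\cap E[C]$ is not in $Y_i^0$, by Lemma~\ref{lem:phases}(a). So we can fix a solid cut $U_e$ of rank less than $j$ with $e\in\delta(U_e)$, and this cut meets $C$. Let
\[
\beta_{C,U}=\frac{h(\delta(U))}{\Delta}+\frac2{x(I_U)}\sum_{e\in I_U\cap E[C]}x_e\,\beta_{C,U_e}.
\]
\end{itemize}
These are nonnegative affine functions of $\tilde x$, computable in polynomial time. At $\tilde x=x$, induction gives
\begin{equation}\label{eq:beta}
\alpha_C\le\frac{6k}\Delta,\qquad \beta_{C,U}\le\frac{5k}{\Delta}(2^{j+1}-1)\le\frac{5k\,4^L}{\Delta}.
\end{equation}

\begin{lemma}\label{lem:reveal}
Let $X$ be a solution, and evaluate the above functions at $\tilde x=\chi^X$. If $\alpha_C<1$, then $X$ fits a scaffold $\cK$ with the following property. Whenever $\beta_{C,U}<1$, every edge of $\delta(U)$ with an endpoint in $C$ lies in $\delta(\cK)$.
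\end{lemma}
\begin{proof}
We build $\cK$ from the top down, starting with $C$. Every member $S$ will have $h(\delta(S))\le2\Delta$. Given $S$, apply Lemma~\ref{lem:cover}, with $m=0$, to the nonempty proper subsets of $S$ whose cut value under $h$ is at most $2\Delta$. Call the resulting sets \emph{parts}. Each such subset is covered by at most $14\Delta/k\le\lambda$ parts.

Let $N_0=V\setminus S$. Obtain $N_{t+1}$ from $N_t$ by adding every part $S'$ not yet in $N_t$ that has $h(E(S',N_t))\ge\tau/(4\lambda)$. If $N_t$ contains $n_t$ parts, then $h(\delta(N_t))\le2\Delta(1+n_t)$, and so
\[
1+n_{t+1}\le(1+n_t)(1+8\Delta\lambda/\tau).
\]
The children of $S$ are the parts in $N_{2L\lambda}$. There are at most $b$ of them, and we recurse on each. The result is a scaffold that $X$ fits.

\begin{claim}
Fix $S\in\cK$ and its sets $N_t$. If $U$ has rank $j$ and $\beta_{C,U}<1$, then $U$ does not split $V\setminus N_{(j+1)\lambda}$.
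\end{claim}
\begin{proof}
We use induction on $j$, and may assume that $U$ splits $S$. Since $h(\delta(U))<\Delta$,
\[
h(\delta(S\cap U))+h(\delta(S\setminus U))\le h(\delta(S))+2h(\delta(U))\le4\Delta.
\]
So for some $\hat U\in\{U,V\setminus U\}$, the set $\hat U\cap S$ is covered by at most $\lambda$ parts. We show that $\hat U\subseteq N_{(j+1)\lambda}$.

The set $\hat U$ is $(k/20)$-connected. If it meets $N_t$ without being contained in it, then some new part meeting $\hat U$ has mass at least $k/(20\lambda)$ to $N_t$, and joins $N_{t+1}$. It therefore suffices to show that $\hat U$ meets $N_{j\lambda}$, or that a part meeting $\hat U$ joins $N_{j\lambda+1}$.

Suppose that $\hat U$ misses $N_{j\lambda}$. As $r\in N_0$, we have $\hat U=U\subseteq S\subseteq C$. Because $\beta_{C,U}<1$, the edges $e\in I_U\cap E[C]$ with $\beta_{C,U_e}\ge1$ have $x$-mass less than $x(I_U)/2$. The remaining edges of $I_U$ have mass at least $\tau/4$. None of them has both endpoints in $V\setminus N_{j\lambda}$. For edges of $\delta(C)$ this holds because $V\setminus N_{j\lambda}\subseteq C$, and for the others it is the induction hypothesis applied to $U_e$. So all these edges join $U$ to $N_{j\lambda}$, and one of the at most $\lambda$ parts meeting $U$ joins $N_{j\lambda+1}$.
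\end{proof}

Now let $\beta_{C,U}<1$ and let $e\in\delta(U)$ have an endpoint in $C$. If $e\in\delta(C)$, we are done. Otherwise let $S$ be the smallest member of $\cK$ containing both endpoints. By the claim, some endpoint lies in a child $S'$ of $S$, and so $e\in\delta(S')$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
Consider the polytope in the variables $\tilde x\in[0,1]^E$ and $(\kappa^C)_C$ defined by two kinds of constraints. For every cluster $C$ we require $(\tilde x,\kappa^C)\in\cQ$. For every interior cut $U$ of every phase $i$ we require
\begin{equation}\label{eq:test}
\sum_{C\in\cC_i}\kappa^C\bigl(E(U\cap C,V\setminus U)\bigr)\ge k-k\sum_{C\in\cC_i:\,C\cap U\ne\emptyset}\bigl(\alpha_C(\tilde x)+\beta_{C,U}(\tilde x)\bigr).
\end{equation}
For every solution $X$, the point $\chi^X$ lies in the projection to $\tilde x$. To see this, take $\kappa^C=\chi^{X\cap\delta(\cK)}$, where $\cK$ comes from Lemma~\ref{lem:reveal} if $\alpha_C<1$ and is empty otherwise. If some $\alpha_C$ or $\beta_{C,U}$ in~\eqref{eq:test} is at least $1$, the right side is not positive. If none is, the left side equals $|X\cap\delta(U)|\ge k$, because the clusters cover $U$.

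By Lemma~\ref{lem:dp}, (F3), and (F4), we can optimize over this polytope. Hence we can optimize and separate over its projection. If $x$ is outside the projection, return a separating inequality. Otherwise find vectors $\kappa^C$ that are feasible together with $\tilde x=x$, and let $\mu_C$ be a decomposition of $(x,\kappa^C)$ into vertices of $\cQ$. Then (a) holds. By~\eqref{eq:beta}, the right side of~\eqref{eq:test} is at least $k-11\ell k^24^L/\Delta\ge k-\xi$, which is (b).
\end{proof}

\subsection{Guarantees on Cuts after Patching}\label{sec:cuts}

For $W\subseteq V\setminus\{r\}$, a \emph{view} on $W$ assigns a value $w_a\in[0,1]$ to each arc with head in $W$, so that $w(\delta^-(U))\ge k$ for every cut $U\subseteq W$. A \emph{patch} of phase $i$ consists of a nonempty \emph{core} $Z\subseteq\cC_i$ and a view on the territory $W(Z)$. A \emph{patching} is a collection of patches in which territories of the same phase are disjoint. Views of different patches need not agree in any way.

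We first construct the function along which a patch fades out. Let $\sigma(U)=x(\delta(U))/k-1$ be the relative slack of a cut.

\begin{lemma}\label{lem:cutoff}
For every core $Z\subseteq\cC_i$ there is a function $\varphi\colon V\to[0,3/5]$, equal to $3/5$ on the clusters of $Z$, such that every solid cut $U$ of phase $i$ satisfies:
\begin{enumerate}[(a),nosep]
\item if $\varphi$ is not identically zero on $U$, then $U\subseteq W(Z)$;
\item $\max_U\varphi-\min_U\varphi\le\frac25\sigma(U)+\xi/k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $s(v)=0$ on the clusters of $Z$. For any other $v$, let $s(v)$ be the minimum of $d_i(S)/k-1$ over the $(k/20)$-connected cuts $S$ that contain $v$ and meet a cluster of $Z$, or $\infty$ if there is none. Define
\[
\varphi(v)=\max\bigl\{0,\tfrac35-\tfrac25s(v)\bigr\}.
\]
If $\varphi(v)>0$ and $v$ is outside the core, then the minimizing cut is open. So $v$ lies in a cluster adjacent to $Z$. Since $U$ is open and $(k/20)$-connected, (a) follows.

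For (b), we claim that $s(v)\le s(u)+d_i(U)/k-1$ for all $u,v\in U$. If $u$ lies in the core, then $U$ itself witnesses this. Otherwise we may assume that $s(u)$ is finite and attained by $S$. The union of the intersecting sets $S$ and $U$ is $(k/20)$-connected, and submodularity gives
\[
d_i(S\cup U)\le d_i(S)+d_i(U)-d_i(S\cap U)\le d_i(S)+d_i(U)-k.
\]
This proves the claim. Finally, $d_i(U)/k-1\le\sigma(U)+\xi/k$, because $O_i$ does not touch $U$.
\end{proof}

The \emph{blend} $\bar y\in[0,1]^A$ of a patching is defined as follows. If $a\in\vec E_i$ has its head $v$ in the territory of a patch of phase $i$, with view $w$ and function $\varphi$, then
\[
\bar y_a=(1-\varphi(v))\,x_a+\varphi(v)\,w_a.
\]
For all other arcs, $\bar y_a=x_a$. Three events can make the blend infeasible.
\begin{itemize}[nosep]
\item A patch of phase $i$ \emph{leaks} if its view has mass at least $\xi$ on $\vec O_i$.
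\item A patch \emph{collides} if there is another patch of its phase, with territory $W'$, such that the view of the first has mass more than $4k/5$ on arcs with tail in $W'$.
\item A cluster $C\in\cC_i$ is \emph{dirty} if $\bar y$ has mass at least $\xi$ on the arcs of $O_i\cap\delta(C)$, counting both directions.
\end{itemize}
All buffer edges are declared \emph{repaired}. An edge of $E_i$ is also repaired if it has an endpoint in the territory of a leaking or colliding patch of phase $i$, or in a cluster within distance $1$ of a dirty cluster in $\Gamma_i$. Let $y_a=\max\{\bar y_a,x_a\}$ on both arcs of each repaired edge, and $y_a=\bar y_a$ elsewhere.

\begin{lemma}\label{lem:glue}
For every patching and every cut $U$, we have $y(\delta^-(U))\ge k-6\xi$.
\end{lemma}
\begin{proof}
Since $y\ge\frac25x$, we only need to consider small cuts.

Call a solid cut $S$ \emph{plain} if $y_a\ge x_a$ on all arcs entering $S$, apart from arcs of total $x$-mass less than $\tau$. Call it \emph{governed} if it is interior and lies in the territory of a patch of its phase that neither leaks nor collides. Every solid cut is plain or governed. Indeed, border cuts are plain by Lemma~\ref{lem:phases}(c). An interior cut of phase $i$ has all but $\tau$ of its mass in $E_i$. It is plain if every $\varphi$ of phase $i$ vanishes on it. Otherwise it lies in a territory by Lemma~\ref{lem:cutoff}(a), and then it is either governed or made plain by the repair.

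Let $S$ be a governed cut of phase $i$, with view $w$, and let $\varphi^+$ and $\varphi^-$ be the maximum and minimum of $\varphi$ on $S$. Old arcs with head in $S$ have $x$-mass less than $\tau$ and $w$-mass less than $\xi$. So every set $A'\subseteq\vec O_{i+1}$ of arcs with heads in $S$ satisfies
\begin{equation}\label{eq:gov}
y(A')\ge(1-\varphi^+)\,x(A')+\varphi^-w(A')-2\xi.
\end{equation}
If moreover $x(A')\ge x(\delta(S))$ and $w(A')\ge k$, then $\varphi^+\le3/5$ and Lemma~\ref{lem:cutoff}(b) give
\begin{equation}\label{eq:solid}
y(A')\ge k+\tfrac25\sigma(S)k-(\varphi^+-\varphi^-)k-2\xi\ge k-3\xi.
\end{equation}
Taking $A'=\delta^-(S)$, we conclude that every solid cut, plain or governed, has $y(\delta^-(S))\ge k-3\xi$.

Now let $U$ be small and not solid. Take $U_1,U_2$ from Lemma~\ref{lem:two} and put $J=\delta(U_1)\cap\delta(U_2)$. Partition $\delta^-(U)$ into $A_1$ and $A_2$, where $A_j$ consists of arcs of edges in $\delta(U_j)$. Then $A_1=\delta^-(U_1)\setminus\vec J$. If $U=U_1\cup U_2$, then also $A_2=\delta^-(U_2)\setminus\vec J$. We have
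\[
x(A_j)\ge(0.95+\sigma(U_j))k\quad\text{and hence}\quad y(A_j)\ge0.38k.
\]
So we are done whenever $y(A_j)\ge0.62k$ for one index $j$. This holds if $U_j$ is a border cut, since then $y(A_j)\ge0.95k-\tau$. Assume from now on that both cuts are interior.

\smallskip\noindent\emph{Case 1: $U_1$ and $U_2$ belong to different phases.}
We may assume that the phase $i$ of $U_2$ is the later one. This is automatic if $U_2\subseteq U_1$, and holds by symmetry otherwise. Then $J\subseteq\delta(U_1)\subseteq O_i$. The at most $\ell$ clusters of $\cC_i$ that meet $U_2$ cover it and are pairwise adjacent. If one of them is dirty, then all of $\delta(U_2)\cap E_i$ is repaired, and $y(A_2)\ge0.95k-\tau$. Suppose that none is dirty. By Lemma~\ref{lem:phases}(a), each edge of $J$ lies in $O_i\cap\delta(C)$ for one of these clusters $C$, so $\bar y(\vec J)\le\ell\xi$. Therefore
\[
y(A_1)\ge y(\delta^-(U_1))-\bar y(\vec J)-x(J)\ge0.95k-(\ell+3)\xi\geq 0.62k.
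\]

\smallskip\noindent\emph{Case 2: they belong to the same phase and $U=U_1\setminus U_2$.}
If $U_1$ is plain, then $y(A_1)\ge0.95k-\tau$. If $U_1$ is governed, apply~\eqref{eq:solid} with $S=U_1$ and $A'=\delta^-(U)$. This is allowed because $x(\delta(U))\ge x(\delta(U_1))$ and $U$ is a cut within the territory.

\smallskip\noindent\emph{Case 3: they belong to the same phase and $U=U_1\cup U_2$.}
We are done if either cut is plain. So let $U_j$ be governed, with view $w^j$ and extreme values $\varphi_j^\pm$. By Lemma~\ref{lem:cutoff}(b),
\[
(1-\varphi_j^+)\,x(A_j)\ge\bigl(0.95(1-\varphi_j^+)+0.4\,\sigma(U_j)\bigr)k\ge0.95(1-\varphi_j^-)k-\xi.
\]
Together with~\eqref{eq:gov}, this gives
\begin{equation}\label{eq:half}
y(A_j)\ge0.95(1-\varphi_j^-)k+\varphi_j^-\,w^j(A_j)-3\xi.
\end{equation}
If one patch governs both cuts, then its view sends $k$ units into $U$, so $w^j(A_j)\ge k/2$ for some $j$. As $\varphi_j^-\le3/5$, inequality~\eqref{eq:half} gives $y(A_j)\ge0.68k-3\xi\geq 0.62k$. If the patches differ, then $w^j(A_j)\ge k-4k/5$ for both $j$, because neither patch collides. Now~\eqref{eq:half} gives $y(A_j)\ge k/2-3\xi$ for both $j$, and the lemma follows.
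\end{proof}

\subsection{Cost of the Three Completions}\label{sec:cost}

We begin by showing that leaks, dirty clusters, and buffers cost very little.

\begin{lemma}\label{lem:repair}
Consider a random set $F\subseteq E$ and a random patching in which each territory consists of at most $M$ clusters. Suppose that, conditioned on the collection of cores, each view has $\Ex[w]\le2x$. Suppose also that each edge of each $E_i$ has an endpoint in the territory of a colliding patch of phase $i$ with probability at most $\rho$. If
\begin{equation}\label{eq:target}
\Ex[\cost(F,\bar y)]+2\rho\,c^\top x\le(2-2\epsilon)\,c^\top x,
\end{equation}
then $\Ex[\Psi(F)]\le(2-\epsilon)c^\top x$.
\end{lemma}
\begin{proof}
Condition on the cores. By Lemma~\ref{lem:phases}(a), a view has expected mass at most $6M\xi^2$ on old arcs. By Markov's inequality it leaks with probability at most $6M\xi$. Similarly, since $\Ex[\bar y]\le2x$, a cluster is dirty with probability at most $12\xi$. Overall, an edge outside the buffers is repaired with probability at most $\rho+12M\xi+24D\xi$. Repairing $e$ adds at most $2c_ex_e$ to the cost. With Lemma~\ref{lem:phases}(d), we get
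\[
\Ex[\cost(F,y)]\le(2-2\epsilon+76M\xi)\,c^\top x.
\]
Lemma~\ref{lem:glue} and Observation~\ref{obs:scale} lose a further factor $1/(1-6\xi)$, which adds at most $13\xi\,c^\top x$. The lemma follows from $100M\xi=\epsilon$.
\end{proof}

Next we identify which completion is cheap. For an arc $a$ of an edge $e\in E_i$ with head in $C\in\cC_i$, let $z_a=\kappa^C_e$. Let $z_a=0$ for all other arcs. By Lemma~\ref{lem:test}(a), $\kappa^C\le x$, so $z\le x$. Let $\zeta_e$ be the smaller $z$-value of the two arcs of $e$. An edge of $E_i$ with endpoints in clusters $C,C'\in\cC_i$, possibly equal, is \emph{near} or \emph{far} according to whether these clusters are. Every edge with $\zeta_e>0$ is near or far.

\begin{lemma}\label{lem:tri}
At least one of the following holds:
\[
\Psi(\emptyset)\le1.9\,c^\top x,\qquad \sum_{e\text{ near}}c_e\zeta_e\ge\tfrac14c^\top x,\qquad \sum_{e\text{ far}}c_ex_e\ge\tfrac14c^\top x.
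\]
\end{lemma}
\begin{proof}
Let $y'$ equal $x$ on the arcs of buffer edges and $\frac35x+\frac25z$ elsewhere. A cut that is not solid receives at least $\frac35\cdot1.9k\ge k$ from $y'$. A border cut receives at least $k-\tau$. An interior cut $U$ has $z(\delta^-(U))\ge k-\xi-\tau$, by Lemma~\ref{lem:test}(b) after discarding the old edges. So $y'$ sends at least $k-2\xi$ into every cut.

If $\cost(\emptyset,z)\le\frac32c^\top x$, then $\cost(\emptyset,y')\le(\frac65+\frac35+4\xi)c^\top x$, and Observation~\ref{obs:scale} gives the first alternative. Otherwise, since $z\le x$,
\[
c^\top\zeta\ge\cost(\emptyset,z)-c^\top x\ge\tfrac12c^\top x.
\]
As $\zeta\le x$, one of the other two alternatives holds.
\end{proof}

\begin{lemma}\label{lem:near}
If $\sum_{e\text{ near}}c_e\zeta_e\ge\frac14c^\top x$, then $\Ex[\Psi(F_1)]\le(2-\epsilon)c^\top x$.
\end{lemma}
\begin{proof}
For each cluster $C$ that is active in Step~2, take the patch with core $Z(C)$ whose view is the sampled vector $w$. Write $W_C=W(Z(C))$. Nearness is symmetric, so by Lemma~\ref{lem:phases}(e) and (f), each $W_C$ consists of at most $M$ clusters, and each cluster lies in at most $M$ sets $W_C$ of its phase. Thus $W_C$ meets at most $M^2$ such sets, and $C$ is active with probability at least $p_1(1-M^2p_1)\ge p_1/2$. This gives
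\[
\Ex[c(F_1)]\ge\frac{p_1}2\sum_{e\text{ near}}c_e\zeta_e\ge\frac{p_1}8c^\top x.
\]
Given the cores, every view has mean $x$, so $\Ex[\bar y]=x$. An edge of $F_1$ has both endpoints in one core and has value $1$ in the corresponding view. Hence $\bar y\ge3/5$ on both its arcs, and
\[
\Ex[\cost(F_1,\bar y)]\le2c^\top x-\tfrac15\Ex[c(F_1)]\le\Bigl(2-\frac{p_1}{40}\Bigr)c^\top x.
\]
By Markov's inequality, the probability that $C$ is active and its patch collides is at most
\[
\sum_{C':\,W_{C'}\cap W_C=\emptyset}p_1^2\cdot\frac{x(E(W_C,W_{C'}))}{4k/5}\le p_1^2\cdot\frac{M\cdot3kM}{4k/5}\le4p_1^2M^2,
\]
where $C'$ ranges over the phase of $C$. So we may take $\rho=8p_1^2M^3=p_1/160$. Then~\eqref{eq:target} holds, because $2\epsilon=p_1/80$.
\end{proof}

For far edges we need views that adapt to arcs that have already been bought. The next lemma says that a sparse random set of free entering arcs can be used with little waste. Its proof combines a gross substitutes property, familiar from discrete convex analysis~\cite{Mur03}, with the correlation gap argument of~\cite{CCPV07}.

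\begin{lemma}\label{lem:absorb}
Let $W$ be a cut, and let $R$ contain each $a\in\delta^-(W)$ independently with probability $qx_a$. One can choose a view $w^R$ on $W$ for each outcome $R$ so that:
\begin{enumerate}[(a),nosep]
\item $w^R_a\le x_a$ for all $a\in\delta^-(W)\setminus R$;
\item $\Ex[w^R_a]\le x_a$ for every arc with both ends in $W$;
\item $\Ex[w^R_a\cdot\mathbf 1_{a\notin R}]\le e^{-q}x_a$ for every $a\in\delta^-(W)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A^\circ$ be the set of arcs with both ends in $W$. Over all choices of views satisfying (a), the vectors $(\Ex[w_a^R\mathbf 1_{a\notin R}])_a$ form a polytope. By the separating hyperplane theorem, it suffices to prove, for each nonnegative weight vector $\gamma$, that
\begin{equation}\label{eq:absorb}
\Ex[g(R)]\le\sum_{a\in A^\circ}\gamma_ax_a+e^{-q}\sum_{a\in\delta^-(W)}\gamma_ax_a.
\end{equation}
Here $g(R)$ is the minimum of $\sum_{a\notin R}\gamma_aw_a$ over views $w$ that satisfy (a). The vector $x$ is always such a view, and $g$ is non-increasing.

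\smallskip\noindent\emph{The function $g$ is supermodular.}
Take a coordinatewise minimal optimal view $w$ and a vertex $v\in W$. Each arc of positive value entering $v$ enters a tight cut $U\subseteq W$. Tight cuts containing $v$ are closed under intersection, so all these arcs enter one tight cut. Hence $w(\delta^-(v))=k$. Given these equations, the cut constraints say that each nonempty $U\subseteq W$ spans mass at most $k(|U|-1)$. By (F2), this places the restriction of $w$ to $A^\circ$ in a matroid polytope.

Dualize the degree equations with multipliers $\pi\in\mathbb{R}^W$, and write $\pi_a$ for the multiplier at the head of $a$. LP duality and the greedy algorithm give $g(R)=\max_\pi\mathcal L(R,\pi)$, where
\[
\mathcal L(R,\pi)=k\pi(W)-\int_0^\infty\mathrm{rank}\{a\in A^\circ:\pi_a-\gamma_a>t\}\,dt-\sum_{a\in\delta^-(W)}x_a(\pi_a-\gamma_a)^+-\sum_{a\in R}\psi_a(\pi_a).
\]
Here $t^+=\max\{t,0\}$ and $\psi_a(t)=t^+-x_a(t-\gamma_a)^+$. The integral is submodular in $\pi$, since the rank function is submodular. Each $\psi_a$ is nondecreasing. With $\wedge$ and $\vee$ denoting coordinatewise minimum and maximum, we thus have
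\[
\mathcal L(R,\pi)+\mathcal L(R',\pi')\le\mathcal L(R\cup R',\pi\wedge\pi')+\mathcal L(R\cap R',\pi\vee\pi').
\]
Choosing $\pi$ and $\pi'$ optimally gives $g(R)+g(R')\le g(R\cup R')+g(R\cap R')$.

\smallskip\noindent\emph{Proof of~\eqref{eq:absorb}.}
By (F1), there is a random integral point of $\vec P$ with mean $x$. Let $T$ be the set of its arcs in $\delta^-(W)$. Then $\Pr[a\in T]=x_a$, and $g^*:=\Ex[g(T)]\le\sum_{a\in A^\circ}\gamma_ax_a$. Let $R_t$ contain each $a\in\delta^-(W)$ with probability $tx_a$, independently of the other arcs and of $T$. Put $u(t)=\Ex[g(R_t)]$. Monotonicity and supermodularity give
\begin{align*}
u'(t)&=\sum_ax_a\Ex[g(R_t\cup\{a\})-g(R_t\setminus\{a\})]\le\sum_ax_a\Ex[g(R_t\cup\{a\})-g(R_t)]\\
&\le\Ex[g(R_t\cup T)-g(R_t)]\le g^*-u(t).
\end{align*}
So $u(q)\le e^{-q}g(\emptyset)+(1-e^{-q})g^*$. Since $g(\emptyset)\le\sum_a\gamma_ax_a$, this proves~\eqref{eq:absorb}.
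\end{proof}

\begin{lemma}\label{lem:far}
If $\sum_{e\text{ far}}c_ex_e\ge\frac14c^\top x$, then $\Ex[\Psi(F_2)]\le(2-\epsilon)c^\top x$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:phases}(f), a cluster fails to be $(1/40)$-separated from at most $121D^4$ clusters. Two far clusters are $(1/40)$-separated, so both are active in Step~3 with probability at least $p_2^2(1-242D^4p_2)\ge p_2^2/2$. Hence
\begin{equation}\label{eq:H}
\Ex\Bigl[\sum_{e\in H}c_ex_e\Bigr]\ge\frac{p_2^2}8c^\top x=10q\,c^\top x.
\end{equation}

Condition on the active clusters. For each active $C\in\cC_i$ we define a patch with core $\{C\}$ and territory $W=W(C)$. Let $R$ contain the arcs of $F_2\cap H_i$ that enter $W$. Add to $R$ each arc of $\delta^-(W)\setminus\vec H_i$ with probability $qx_a$, using independent auxiliary coins. Then $R$ is distributed as in Lemma~\ref{lem:absorb}. The view $w$ of the patch is the average of $w^R$ over the auxiliary coins. It has three properties:
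\begin{itemize}[nosep]
\item $\Ex[w_a]\le(q+e^{-q})x_a\le(1+q^2/2)x_a$ for every arc with head in $W$;
\item $\Ex[w_a\mathbf 1_{a\notin\vec F_2}]\le(1-q+q^2/2)x_a$ for every $a\in\delta^-(W)\cap\vec H_i$;
\item always $w_a\le2x_a$ for every $a\in\delta^-(W)$ that is not an arc of $F_2\cap H_i$.
\end{itemize}

By the first property, an edge outside $H$ contributes at most $(2+0.6q^2)c_ex_e$ to the expectation of $\cost(F_2,\bar y)$. Each arc of an edge $e\in H$ enters a territory at a vertex with $\varphi=3/5$. By the second property, $e$ contributes at most
\[
\Bigl(q+2\bigl(\tfrac25+\tfrac35(1-q+q^2/2)\bigr)\Bigr)c_ex_e=\bigl(2-q/5+0.6q^2\bigr)c_ex_e.
\]
Averaging over the active clusters and using~\eqref{eq:H}, we obtain $\Ex[\cost(F_2,\bar y)]\le(2-1.4q^2)c^\top x$.

It remains to bound collisions, again conditioned on the active clusters. Let $C,C'\in\cC_i$ be active and distinct. By the third property, the view of $C$ has mass at most $k/20$ on those arcs from $W(C')$ that are not arcs of $F_2\cap H_i$. Each territory contains just one active cluster of its phase. So a collision with $C'$ requires that $C$ and $C'$ are far and that the number $N$ of edges of $F_2\cap H_i$ between them exceeds $3k/4$. Since $k\ge2$, this means $N\ge2$ and $N(N-1)\ge k^2/4$. By independence and Markov's inequality, this has probability at most
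\[
\frac{4q^2\,x(E(C,C'))^2}{k^2}\le\frac{4q^2\theta\,x(E(C,C'))}k.
\]
Summing over $C'$, the patch of $C$ collides with probability at most $12q^2\theta\le\theta$. So we may take $\rho=2\theta=q^2/4$. Then~\eqref{eq:target} holds, because $0.9q^2\ge2\epsilon$.
\end{proof}

\subsection{Running Time and Proof of the Rounding Theorem}\label{sec:time}

The one remaining ingredient is the dynamic program.

\begin{proof}[Proof of Lemma~\ref{lem:dp}]
A \emph{label} of a cut $S$ consists of a set $K_S\subseteq\delta(S)$ with $|K_S|\le2\Delta$ and a function $f_S\colon2^{T_S}\to\{0,\dots,k\}$. Here $T_S$ is the set of endpoints of $K_S$ in $S$. The set $V$ has a single label, with $K_V=T_V=\emptyset$ and $f_V(\emptyset)=k$.

Consider a scaffold $\cK$ with a label on each member. For $S\in\cK\cup\{V\}$, let $E^\circ_S$ be the set of edges that lie inside $S$ but inside none of its children. These sets partition $E$. Call $w\in[0,1]^E$ \emph{admissible} if $w$ agrees with $\chi^{K_S}$ on $\delta(S)$ for every $S\in\cK$, and if for every $S\in\cK\cup\{V\}$ and every nonempty $U\subsetneq S$,
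\begin{equation}\label{eq:local}
w(\delta(U)\cap E^\circ_S)+\sum_{\substack{S'\text{ child of }S\\U\text{ splits }S'}}f_{S'}(U\cap T_{S'})\ge f_S(U\cap T_S).
\end{equation}
Let $\cQ$ be the convex hull of the pairs $(w,\chi^K)$, over all labeled scaffolds and admissible $w$, where $K=\bigcup_SK_S$. For one labeled scaffold the constraints have $0/1$ coefficients and bounded integer right sides. So the vertices of $\cQ$ have polynomial encoding length.

\smallskip\noindent\emph{Property (a).}
By induction from the leaves, \eqref{eq:local} implies $w(\delta(U)\cap E[S])\ge f_S(U\cap T_S)$ for all nonempty $U\subsetneq S$. For $S=V$ this says that $w\in P$.

\smallskip\noindent\emph{Property (b).}
Take $w=\chi^X$ and $K_S=X\cap\delta(S)$. Let $f_S(T)$ be the minimum of $k$ and all values $|X\cap\delta(U)\cap E[S]|$ with $\emptyset\ne U\subsetneq S$ and $U\cap T_S=T$. Since $X$ is a solution, $f_V(\emptyset)=k$. To verify~\eqref{eq:local}, we may assume that every term of the sum is below $k$. In each split child $S'$, replace $U\cap S'$ by a set attaining $f_{S'}(U\cap T_{S'})$. This does not change which edges of $X\cap E_S^\circ$ are cut. It does not change $U\cap T_S$ either, because $T_S\cap S'\subseteq T_{S'}$. The new set splits $S$, and the left side of~\eqref{eq:local} is the number of edges of $X\cap E[S]$ that it cuts. This number is at least $f_S(U\cap T_S)$.

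\smallskip\noindent\emph{Optimization.}
A state is a labeled set $S$, where $S=V$ or $S$ is a cut with $x(\delta(S))\le2\Delta$. By (F3) there are polynomially many states. The value of a state is the best contribution of $E[S]$ to the given linear objective, and we compute these values in order of increasing $|S|$. For a state $S$, enumerate all choices of at most $b$ disjoint labeled children $S'\subsetneq S$ with $K_{S'}\cap\delta(S)=K_S\cap\delta(S')$. For each choice, add the values of the children to the best contribution of $E_S^\circ$. The labels of the children determine $K\cap E^\circ_S$ and fix $w$ on each set $\delta(S')\cap E_S^\circ$; choices with contradictory labels are discarded. What remains is a linear program in the other coordinates of $E_S^\circ$, with constraints~\eqref{eq:local}. These local conditions are equivalent to admissibility, because the members of $\cK$ crossed by an edge of $E_S^\circ$ form at most two chains descending from children of $S$.

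To separate~\eqref{eq:local}, guess $U\cap T_S$. For each child $S'$, also guess $U\cap T_{S'}$ and whether $U$ misses, contains, or splits $S'$. There are constantly many guesses, and we skip those that no set $U$ realizes. Among the edges of $\delta(S')$, only those in $K_{S'}$ have nonzero value. So, given the guess, \eqref{eq:local} depends only on where we place the vertices of $S$ that lie in no child. The worst placement is a minimum cut. If necessary, we also guess one vertex in $U$ and one in $S\setminus U$ to ensure that $U$ splits $S$. By (F4), each linear program is solvable in polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
By (F3) we can list all cuts of value at most $3k$, and minimum cut computations tell which of them are $(k/20)$-connected or solid. By Lemmas~\ref{lem:cover} and~\ref{lem:phases}(b), we can therefore compute the phases, the graphs $\Gamma_i$, and the territories in polynomial time. The test takes polynomial time by Lemma~\ref{lem:test}, and the completions do so by (F1).

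If the test returns an inequality, we have the first outcome. Otherwise Algorithm~1 returns a solution. By Lemmas~\ref{lem:tri}, \ref{lem:near}, and~\ref{lem:far}, one of the three completions has expected cost at most $(2-\epsilon)c^\top x$, and hence so does the cheapest. The constant $\epsilon$ defined in Section~\ref{sec:alg} does not depend on $k$.
\end{proof}

\end{document}
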